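\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Def}{Definition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Thm}[Def]{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{General Type for Quotients and Subvarieties of Moduli Spaces of Abelian Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\Gamma_t$ be the paramodular group of level $t$, so that $\A_t=\HH_2/\Gamma_t$ classifies abelian surfaces with a polarization of type $(1,t)$. This threefold is unirational for a number of small $t$ (see Gross and Popescu \cite{GP}). It is of general type if $t=p^2$ for a prime $p\ge11$ (O'Grady \cite{OG}, Gritsenko and Sankaran \cite{GS}) or if $t\ge173$ is prime (Sankaran \cite{San97}). The strongest published result for primes (cf.\ \cite{San20}) is the theorem of Erdenberger \cite{Erd}: $\A_p$ is of general type if $p\ge37$ and $\Gamma_p$ has a nonzero cusp form of weight $2$. This covers $p>71$ and $p=37,43,53,61,67$.

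The property of being of general type passes neither to finite quotients nor to subvarieties. We will strengthen Erdenberger's theorem in both of these directions, with explicit bounds and without assuming that $t$ is prime.

The quotient we consider is $\A_t^+$, in which a surface is identified with its dual. Gritsenko and Hulek \cite{GH} showed that for $p$ prime $\A_p^+$ is the moduli space of the associated Kummer surfaces. They also observed that the lifts of Jacobi forms, on which \cite{San97} and \cite{Erd} depend, say nothing about its Kodaira dimension. Canonical forms on some $\A_t^+$ were later constructed in \cite{GPY} and \cite{GW}, and Ibukiyama \cite{Ibu} proved that they exist for all primes $p>241$. We will show that \emph{$\A_t^+$ is of general type for every $t\ge2647$}. We know of no earlier explicit bound. We will also prove that the criterion involving a form of weight $2$ is valid for both $\A_t$ and $\A_t^+$ whenever $t\ge17$. This contains the theorem of \cite{Erd}, and it applies to $\A_t^+$ for $t=587,713,893$.

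As for subvarieties, we will show that \emph{for $t\ge4428$ all surfaces in $\A_t$ are of general type, apart from finitely many Humbert surfaces}. For $t\ge141676$ finitely many Humbert surfaces contain all subvarieties of positive dimension which are not of general type, and their closures together with the boundary contain all entire curves. So the conjectures of Green--Griffiths and Lang hold for these $\A_t$.

The proofs replace the form of weight $2$ by a sum of Kudla's Green functions \cite{Kud}, taken over a lattice and over its dual. The modularity of the Kudla--Millson theta series \cite{KM}, which here amounts to Poisson summation, determines the curvature of this sum exactly. Our main task is to bound its growth at fixed points and at the boundary. Related asymptotics for the theta series itself were obtained by Garc\'ia \cite{Gar}. Multiplying the invariant metric by the norm of a modular form is an idea going back to Nadel \cite{Nad}. It was applied to Hilbert modular varieties in \cite{RT,CRT} and to subvarieties of locally symmetric varieties in \cite{Cad}; see also \cite{Bru}.

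Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:deg} reduces our assertions to estimates along punctured discs. The Green function is introduced in Section~\ref{sec:green} and estimated in Sections~\ref{sec:int} and~\ref{sec:bd}. In Section~\ref{sec:forms} we produce the cusp forms we need, and Section~\ref{sec:concl} contains the main theorems.

\section{Preliminaries}\label{sec:prelim}

We assume $t\ge17$ throughout. Let $\iota$ be the Fricke involution and $\Gamma_t^+=\Gamma_t\cup\Gamma_t\iota$, so that $\A_t^+=\HH_2/\Gamma_t^+$. The lattice $L=2U\oplus\langle2t\rangle$ has signature $(3,2)$ and determinant $2t$. Put $V=L\otimes\R$ and let $\cD$ be a component of
\[
\{[Z]\in\mathbb{P}(V\otimes\C)\,;\ (Z,Z)=0,\ P(Z):=-(Z,\bar Z)>0\}.
\]
By \cite[Lemma~1.1 and the discussion before Corollary~1.3]{GH} the exterior square identifies $\HH_2$ with $\cD$ in such a way that $\Gamma_t^+/\pm1$ becomes a group of isometries $\gamma$ of $L$ satisfying
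\begin{equation}\label{eq:stable}
(\gamma-1)L^\vee\subset L .
\end{equation}
The elements of determinant $1$ are those coming from $\Gamma_t$. We write $\Gamma$ for the image of either $\Gamma_t$ or $\Gamma_t^+$. Let $X=\cD/\Gamma$, let $\bar X$ be its Satake compactification, and let $X^\circ\subset X$ be the image of the points with trivial stabilizer. The \emph{Humbert surfaces} are the images of the divisors $H_v=\{(v,Z)=0\}$ with $v\in L^\vee$, $(v,v)>0$. Subvarieties are irreducible, and are said to be of general type if a smooth projective model is.

A modular form of weight $k$ is a holomorphic function $F$ on the cone over $\cD$, homogeneous of degree $-k$ and $\Gamma$--invariant up to the character $1$ or $\det$. Its norm is $\|F\|^2=|F|^2P^k$, which is bounded for cusp forms. We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $\omega=-dd^c\log P$. Then $dd^c\log\|F\|^2\ge-k\omega$.

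Contracting the residue form of the quadric cone with the Euler field gives a $3$--form $\Omega$. It satisfies $g^*\Omega=\det(g)\Omega$ for complex isometries $g$, and $(hZ)^*\Omega=h^3Z^*\Omega$ for maps $Z$ to the cone and nowhere vanishing functions $h$. Up to a constant, $\omega^3=|\Omega|^2/P^3$.

Each point of $\cD$ determines quadratic forms
\[
R_v=2|(v,Z)|^2/P(Z),\qquad q_x(v)=(v,v)+2xR_v\qquad(x>\tfrac12)
\]
on $V$. On the negative plane spanned by $\Re Z$ and $\Im Z$ the form $q_x$ is $-(2x-1)(\ ,\ )$, and on its orthogonal complement $V_+$ it is $(\ ,\ )$. In particular $q_x$ is positive definite. If $P(Z_0)=1$, we have coordinates $\xi\in V_+\otimes\C$ near $[Z_0]$ given by
\begin{equation}\label{eq:coord}
Z=Z_0+\xi+\tfrac12(\xi,\xi)\bar Z_0,\qquad P(Z)=1-|\xi|^2+\tfrac14|(\xi,\xi)|^2 .
\end{equation}

\begin{Lem}\label{lem:ricci}
Let $Y\subset\cD$ be a complex submanifold of dimension $d$, and let $h$ be the density of $\omega^d|_Y$ in local coordinates. Then $dd^c\log h\ge d\cdot\omega|_Y$.
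\end{Lem}
\begin{proof}
The potential $-\log P$ equals $|\xi|^2+\frac12|\xi|^4-\frac14|(\xi,\xi)|^2$ up to terms of order $6$. So the bisectional curvature at two unit vectors $\xi,\xi'$ is
$-1-|(\xi,\bar\xi')|^2+|(\xi,\xi')|^2$.
Let $\xi$ be tangent to $Y$, and sum over an orthonormal basis $\xi'$ of the tangent space of $Y$. By Bessel's inequality the sum is at most $-d-1+1$. The Ricci curvature of $Y$ is no larger, by the Gauss equation.
\end{proof}

We will use \eqref{eq:stable} through the following lemma. We write $\det(q|S)$ for the Gram determinant of a form $q$ on a lattice $S$.

\begin{Lem}\label{lem:wall}
Let $\gamma\in\Gamma$, $J=(\gamma-1)V$ and $S=L\cap J$. Suppose that the vectors $v_i=(\gamma-1)v_i'$ form a basis of $J$. Then every quadratic form $q$ on $J$ satisfies
\[
|\det(q|S)|\le\frac{|\det(q(v_i,v_j))|}{|\det((v_i',v_j))|}.
\]
\end{Lem}
\begin{proof}
As $\ker(\gamma-1)=J^\perp$, the rule $\chi((\gamma-1)v',v)=(v',v)$ defines a nondegenerate bilinear form on $J$, the Wall form of $\gamma$. The right hand side is $|\det q/\det\chi|$, which is independent of the basis. Take the $v_i$ to be a basis of $S$. Since $S$ is primitive, there are $v_i^*\in L^\vee$ with $(v_i^*,v_j)=\delta_{ij}$. The vectors $(\gamma-1)v_i^*$ form the dual basis with respect to $\chi$, and they lie in $S$ by \eqref{eq:stable}. So the Gram matrix of $\chi$ has an integral inverse, and $|\det\chi|\le1$.
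\end{proof}

Suppose that $\gamma\in\Gamma$ has Jordan decomposition $\gamma_s\exp N$, with $\gamma_s$ of finite order $e$. We put
\[
V_0=\ker(\gamma_s-1),\quad V_1=V_0^\perp,\quad r=\dim V_1,\quad D=\det(1-\gamma_s|V_1).
\]
Both subspaces are rational and nondegenerate, $D\le2^r$, and $\det\gamma=(-1)^r$. If $N$ vanishes on $V_0$, then $J=V_1$ and Lemma~\ref{lem:wall} gives
\begin{equation}\label{eq:detS}
|\det(L\cap V_1)|\le D .
\end{equation}
Since $2t>2^5$, this shows that $V_0$ is never zero. A fixed point of an element $\gamma\ne1$ of finite order is orthogonal to $V_0$ or to $V_1$. Hence $X\setminus X^\circ$ is contained in the union of the Humbert surfaces.

Our plan is to find cusp forms $F$ such that a small power of $\|F\|$ cancels the poles which the volume form $\omega^d$ acquires on smooth projective models. The curvature that remains will make the canonical bundle big.

\section{Degenerations}\label{sec:deg}

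A \emph{test map} of dimension $d$ is a holomorphic map $f:\Delta^*\times\Delta^{d-1}\to X^\circ$, where $\Delta$ is the unit disc. We denote the coordinates by $(s,w)$ and write $s=\exp(2\pi i\tau)$ and $\eta=\Im\tau$. All estimates refer to fixed $w$, $0\le\Re\tau\le1$ and $\eta\to\infty$. The constants may depend on $f$ and $w$.

We recall the monodromy theorem and the nilpotent orbit theorem \cite[(4.5), (4.12), (6.1)]{Sch}. The monodromy of $f$ has the form $\gamma=\gamma_s\exp N$ considered above, with $N^3=0$. A lift of $f$ to $\cD$ is given by
\[
Z=\exp(\tau N)\,a(\sigma,w),\qquad\sigma=\exp(2\pi i\tau/e),
\]
where $a$ is holomorphic and nonzero near $(0,w)$. Moreover $a_0=a(0,w)$ is an eigenvector of $\gamma_s$, and $[\exp(\tau N)a_0]\in\cD$ for large $\eta$.

The vector $a_0$ lies in the complexification of one of $V_0$ and $V_1$, and that space then contains a negative plane. We call the other one $W$. It is positive definite and orthogonal to $a_0$. Being skew and nilpotent, $N$ vanishes on $W$.

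If $N\ne0$, its Jordan type is $(2,2,1)$ or $(3,1,1)$. So $N$ has rank $2$, and its image has a basis $\ell,\nu$ with $N\ell=0$ and
\begin{equation}\label{eq:N}
Nv=(v,\ell)\nu-(v,\nu)\ell,\qquad(\ell,\ell)=(\ell,\nu)=0 .
\end{equation}
Put $\mu=1-1/e$ if $N=0$, and $\mu=1$ otherwise. Let $B_\tau\subset\cD$ be the ball with centre $[Z]$ and radius $|\sigma|$ for the metric $\omega$.

\begin{Lem}\label{lem:asymp}
For every test map the following hold.
\begin{enumerate}
\item $P(Z)$ is bounded away from $0$, and tends to infinity if $N\neq0$.
\item On $B_\tau$ we have $R_v\le C|\sigma|^2(v,v)$ for all $v\in W$.
\item Let $N\ne0$ and fix $x>\frac12$. On $B_\tau$ the Gram determinant of $q_x$ on $\ell,\nu$ is $(\delta(x)+o(1))\eta^{-2}$, where $\delta$ is one of the functions $x^2$ and $2x(2x-1)$.
\item The density of $f^*\omega^d$ is $O(|s|^{-2\mu})$.
\end{enumerate}
\end{Lem}
\begin{proof}
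Replacing $a$ by $a_0$ changes $Z$ by a quantity which is exponentially small in $\eta$. For $Z=\exp(\tau N)a_0$ we get
$P(Z)=P_0(\eta):=-(\exp(2i\eta N)a_0,\bar a_0)$.
This is a polynomial of degree at most $2$ which is positive for large $\eta$. Put $\alpha=(Z,\ell)$ and $\beta=(Z,\nu)$. By \eqref{eq:N} we have $P_0'=-4\Im(\bar\alpha\beta)$ and $P_0''=-4|\alpha|^2(\nu,\nu)$. Therefore the Gram determinant in (3) equals
\[
\frac{16x^2\Im(\bar\alpha\beta)^2}{P_0^2}+\frac{4x|\alpha|^2(\nu,\nu)}{P_0}
=x^2\Big(\frac{P_0'}{P_0}\Big)^2-x\,\frac{P_0''}{P_0}.
\]
It is positive, so $P_0$ has degree $1$ or $2$ when $N\ne0$. This proves (1), and it proves (3) at the centre of $B_\tau$. For $v\in W$ the actual lift satisfies $(v,Z)=(v,a-a_0)$, which proves (2) at the centre.

Any point of $B_\tau$ is obtained from the centre by an isometry which differs from $1$ by $O(|\sigma|)$ in the operator norm of $q_1$. So $\sqrt{R_v}$ varies on $B_\tau$ by at most $C|\sigma|\sqrt{q_1(v)}$. Hence (2) and (3) hold on all of $B_\tau$.

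By the Schwarz lemma the vectors $\partial/\partial w_j$ have bounded length for $f^*\omega$, and $\partial/\partial s$ has length $O(|s|^{-1})$. If $N=0$, the lift extends to a holomorphic map to $\cD$ in the variable $\sigma$, and the last bound improves to $O(|s|^{1/e-1})$. Hadamard's inequality now gives (4).
\end{proof}

\begin{Def}
A cusp form $F$ of weight $k$ is \emph{$d$--admissible} if there is an $n>k/d$ with the following property. For every test map $f$ of dimension $d$ and every fixed $w$, the density of $f^*(\|F\|^{2/n}\omega^d)$ is bounded as $s\to0$.
\end{Def}

\begin{Prop}\label{prop:crit}
Let $F$ be $d$--admissible and let $z\in X^\circ$ with $F(z)\neq0$. Then every $d$--dimensional subvariety $Y\subset X$ through $z$ is of general type. If $d=1$, every holomorphic map $\C\to\bar X$ whose image contains $z$ is constant.
\end{Prop}
\begin{proof}
Let $\tilde Y$ be a smooth projective compactification of $Y^\circ=Y_{\mathrm{reg}}\cap X^\circ$. In a chart of $\tilde Y$ let $\varphi$ be the logarithm of the density of $\|F\|^{2/n}\omega^d$. By Lemma~\ref{lem:ricci} it is plurisubharmonic on $Y^\circ$, with
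\begin{equation}\label{eq:pos}
dd^c\varphi\ge(d-k/n)\,\omega .
\end{equation}
Near a general point of a divisor in $\tilde Y\setminus Y^\circ$ the inclusion of $Y^\circ$ is a test map. On each slice $\varphi(\cdot,w)$ is bounded above near $0$, so the maximum principle gives $\varphi(s,w)\le\max_{|s'|=1/2}\varphi(s',w)$ for $|s|<\frac12$. Thus $\varphi$ is locally bounded above. It therefore extends as a plurisubharmonic function over these points, and then over the remaining set of codimension at least $2$.

We obtain a singular metric on $K_{\tilde Y}$ with positive curvature current $T$. By \cite[Theorem~1.2]{Bou} the volume of $K_{\tilde Y}$ is at least $\int T_{\mathrm{ac}}^d$, where $T_{\mathrm{ac}}$ is the absolutely continuous part. This is positive by \eqref{eq:pos}.

For a nonconstant map $\C\to\bar X$ through $z$, the preimage of $\bar X\setminus X^\circ$ is discrete. The same construction gives a subharmonic function $\varphi\not\equiv-\infty$ on $\C$. Since $\|F\|$ is bounded, \eqref{eq:pos} yields $\partial_s\partial_{\bar s}\varphi\ge\varepsilon\exp\varphi$ with $\varepsilon>0$. This contradicts the Ahlfors--Schwarz lemma \cite[Lemma~3.2]{Dem97}.
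\end{proof}

\section{A Green function}\label{sec:green}

For a parameter $u>0$ put $c=u^{5/2}/\sqrt{2t}$ and
\[
\Theta_x=\sum_{v\in L\setminus0}\exp(-\pi q_x(v)/u)+c\sum_{v\in L^\vee\setminus0}\exp(-\pi u\,q_x(v)),
\qquad G=\int_1^\infty\Theta_x\,\frac{dx}{x}.
\]
The function $G:\cD\to[0,\infty]$ is $\Gamma$--invariant.

\begin{Prop}\label{prop:green}
$G$ is locally integrable, and $dd^cG=(1+c)\,\omega-T$, where $T$ is a convergent sum of positive multiples of the currents $[H_v]$. For every $b>0$ the function $\exp(bG)$ is integrable near each point which lies on no $H_v$.
\end{Prop}
\begin{proof}
Let $E(y)=\int_1^\infty\exp(-xy)\,dx/x$. With $y=1/u$ or $y=u$, and apart from the factor $c$, the term of $G$ belonging to $v$ is
\[
g_v=\exp(-\pi y(v,v))\,E(2\pi yR_v)\le\exp(-\pi yq_1(v))\log\Big(1+\frac1{2\pi yR_v}\Big).
\]
On a compact set the last logarithm has $L^1$--norm bounded independently of $v\in L^\vee\setminus0$. Indeed, the functions $\log R_v$ with $v$ on a sphere in $V$ are bounded in $L^1_{\mathrm{loc}}$. So the series converges in $L^1_{\mathrm{loc}}$.

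We have $dd^c\log R_v=\omega+[H_v]$, where $H_v$ is empty if $(v,v)\le0$. Since $E(y)+\log y$ is smooth at $0$, the current $dd^cg_v+\exp(-\pi y(v,v))[H_v]$ is a smooth form. We evaluate it by the chain rule at the origin of the coordinates \eqref{eq:coord}. Its ratio to $\omega$ on a unit tangent vector $\xi$ is $\phi(\sqrt y\,v)$, where
\[
\phi(v)=\big(4\pi|(v,\xi)|^2-1\big)\exp(-\pi q_1(v)).
\]
Splitting $\xi$ into real and imaginary parts shows that $\phi$ is a sum of Hermite functions of degree $2$. Its Fourier transform for the Euclidean structure $q_1$ is therefore $-\phi$. The Euclidean dual of $L$ is the image of $L^\vee$ under the map which is $1$ on $V_+$ and $-1$ on $V_+^\perp$, and this map preserves $\phi$. Hence Poisson summation gives
\[
\sum_{v\in L}\phi(v/\sqrt u)+c\sum_{v\in L^\vee}\phi(\sqrt u\,v)=0 .
\]
As $\phi(0)=-1$, the terms with $v\ne0$ add up to $1+c$. This proves the formula.

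By dominated convergence the Lelong number of $T$ at a point is the sum of those of its terms. It is thus zero off the $H_v$. The last assertion follows from Skoda's lemma \cite[Lemma~5.6]{Dem12}, by which $\exp(-\psi)$ is integrable near a point where the plurisubharmonic function $\psi$ has Lelong number zero.
\end{proof}

Since $-\log|s|^2=4\pi\eta$, we measure the growth of $G$ along a test map by
\[
\ord G=\liminf_{\eta\to\infty}\ \frac1{4\pi\eta}\inf_{B_\tau}G .
\]
Our lower bounds rest on another consequence of Poisson summation. For a positive definite form $q$ on a lattice $M$ of rank $m$,
\begin{equation}\label{eq:theta}
\sum_{v\in M}\exp(-\pi yq(v))\ge y^{-m/2}\det(q|M)^{-1/2}.
\end{equation}
From now on we assume $u\ge5\pi/3$ and $c\le1$, and we put
\[
\rho=\frac{u^{r/2}}{\sqrt D},\qquad
\kappa=\begin{cases}u/2\pi&\text{if }X=\A_t,\\ \sqrt{u/2}-1&\text{if }X=\A_t^+.\end{cases}
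\]
Then $\rho\ge1$. Also $\kappa\le u/2\pi$ in both cases, because $\sqrt{u/2}-1\le u/8$.

\section{Singularities in the interior}\label{sec:int}

A test map with $N=0$ tends to a point of $X$, which lies outside $X^\circ$ if $e>1$. There $G$ grows because of the divisors $H_v$ with $v\in W$. The same argument applies at the boundary as long as $N$ vanishes on $V_0$.

\begin{Lem}\label{lem:heegner}
If $e>1$ and $N$ vanishes on $V_0$, then $\ord G\ge(\rho-1)/e$.
\end{Lem}
\begin{proof}
Let $1\le x\le|\sigma|^{-2}/\eta$. By Lemma~\ref{lem:asymp}(2) we have $q_x(v)\le(1+C/\eta)(v,v)$ for $v\in W$, everywhere on $B_\tau$.

If $W=V_1$, we apply \eqref{eq:theta} and \eqref{eq:detS} to $L\cap W$. This shows that the first sum in $\Theta_x$ is at least $\rho-1-o(1)$.

If $W=V_0$, we use $L^\vee\cap W$ instead. It is dual to the projection of $L$ to $W$, so its determinant is $|\det(L\cap V_1)|/2t\le D/2t$. The second term of $\Theta_x$ is then at least
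\[
c\,u^{-(5-r)/2}\sqrt{2t/D}-c-o(1)\ge\rho-1-o(1).
\]
Both estimates are uniform in $x$. The integral of $dx/x$ over our range is $4\pi\eta/e-\log\eta$, and the lemma follows.
\end{proof}

\begin{Lem}\label{lem:num}
If $e>1$, then $\rho-1\ge\kappa(e-1)$. If moreover $N$ is nonzero on $V_1$, then $\rho-1\ge\kappa e$.
\end{Lem}
\begin{proof}
We know that $1\le r\le4$, and that odd $r$ occurs only for $\A_t^+$. The second assertion concerns only $r\ge3$. The characteristic polynomial of $\gamma_s$ on $V_1$ is a product of cyclotomic polynomials $\Phi_j$ with $j>1$, and $D$ is its value at $1$.

If $r=1$, then $e=D=2$ and $\rho-1=\kappa$.

If $r=2$, then $(e,D)$ is $(2,4)$, $(3,3)$, $(4,2)$ or $(6,1)$. In each case $D^{-1/2}-(e-1)/2\pi>\frac15$. So $\rho-\kappa(e-1)>u/5>1$.

If $r=3$, then $e\le6$ and $D\le8$. With $y=\sqrt{u/2}>1.6$ we get
\[
\rho-1\ge y^3-1=\kappa(y^2+y+1)>5\kappa .
\]
If $N\ne0$ on $V_1$, it is a single Jordan block there. Then $\gamma_s=-1$ on $V_1$ and $e=2$.

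If $r=4$, then either $e\le6$ and $D\le16$, or the polynomial is one of $\Phi_8$, $\Phi_{10}$, $\Phi_{12}$, $\Phi_3\Phi_4$, $\Phi_4\Phi_6$, so that $e\le12$ and $D\le6$. In both cases $u/\sqrt D-e/2\pi>\frac15$. So $\rho-\kappa e>u/5>1$.
\end{proof}

\section{Extension to the boundary}\label{sec:bd}

In the remaining case, which includes unipotent monodromy, the growth of $G$ comes from bounded values of $x$. Here both sums in $\Theta_x$ contribute.

\begin{Lem}\label{lem:cusp}
If $N$ is nonzero on $V_0$, then $\ord G\ge\rho u/2\pi$.
\end{Lem}
\begin{proof}
We have $W=V_1$ and $\ell,\nu\in V_0$, and $J=(\gamma-1)V$ is the direct sum of $V_1$ and $\R\ell+\R\nu$. For $v\in V_0$ formula \eqref{eq:N} gives
\[
(\gamma-1)v=(v,\ell)\nu-\big((v,\nu)+\tfrac12(\nu,\nu)(v,\ell)\big)\ell .
\]
So the Wall form has determinant $1$ on $\ell,\nu$. On an orthonormal basis of $V_1$ it has determinant $\pm1/D$, and it is block diagonal. Let $S=L\cap J$. The determinant of a positive definite matrix is at most the product of those of its diagonal blocks. Hence Lemma~\ref{lem:wall} and Lemma~\ref{lem:asymp}(2),(3) give, for fixed $x>\frac12$ and uniformly on $B_\tau$,
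\[
\det(q_x|S)\le(D\,\delta(x)+o(1))\,\eta^{-2}.
\]
The form dual to $q_x$ under $(\ ,\ )$ is $q_{x^*}$, where $x^*=x/(2x-1)$. The lattice $L^\vee\cap J^\perp$ is dual to $L/S$. Therefore
\[
\det(q_x|L^\vee\cap J^\perp)=\frac{\det(q_{x^*}|S)}{\det(q_{x^*}|L)}=\frac{(2x-1)^2}{2t}\det(q_{x^*}|S).
\]
We apply \eqref{eq:theta} to $S$, which has rank $r+2$, and to $L^\vee\cap J^\perp$, which has rank $3-r$. The result is
\[
\liminf_{\eta\to\infty}\ \frac1\eta\inf_{B_\tau}\Theta_x\ge\rho u\left(\frac1{\sqrt{\delta(x)}}+\frac1{(2x-1)\sqrt{\delta(x^*)}}\right).
\]
If $\delta(x)=x^2$, the bracket is $2/x$, and its integral against $dx/x$ over $[1,\infty)$ is $2$. If $\delta(x)=2x(2x-1)$, the integral is
\[
\int_1^\infty\left(\frac1{\sqrt{2x(2x-1)}}+\frac1{\sqrt{2x}}\right)\frac{dx}x=(2-\sqrt2)+\sqrt2=2
\]
as well. Fatou's lemma gives $\ord G\ge2\rho u/4\pi$.
\end{proof}

If $\gamma=1$, then $\mu=0$, while $G\ge0$. Together with Lemmas~\ref{lem:heegner}, \ref{lem:num} and~\ref{lem:cusp} this proves

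\begin{Cor}\label{cor:ord}
Every test map satisfies $\ord G\ge\kappa\mu$.
\end{Cor}

\section{Construction of cusp forms}\label{sec:forms}

We pass from $G$ to modular forms by the $L^2$ method which Demailly uses to approximate plurisubharmonic functions \cite{Dem12}.

\begin{Prop}\label{prop:forms}
Suppose that $u\ge5\pi/3$, $c\le1$ and $1+c<d\kappa$. If $z\in X$ lies on no Humbert surface, there is a $d$--admissible cusp form $F$ with $F(z)\ne0$.
\end{Prop}
\begin{proof}
Choose $b$ with $1/\kappa<b<d/(1+c)$. Choose cusp forms $g_1,\dots,g_j$ of a common weight $m$ for which $z$ is an isolated common zero. Put $k=\lceil nb(1+c)\rceil+3m+4$, with $n$ so large that $k<dn$ and $b\kappa-1>7/n$.

Let $X'\subset X^\circ$ be an affine neighbourhood of $z$. On the line bundle of forms of weight $k-3$ over $X'$ consider the singular metric
\[
\|\cdot\|^2\exp(nbG)\Big(\sum\|g_i\|^2\Big)^{-3}.
\]
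By Proposition~\ref{prop:green} its curvature is at least $\omega$, and it is locally integrable on a punctured neighbourhood of $z$. It is not integrable at $z$.

Take a local holomorphic $3$--form with values in this bundle which is nonzero at $z$, and multiply it by a cut--off function. H\"ormander's theorem \cite[Corollary~5.3]{Dem12} allows us to make the product holomorphic by subtracting a square integrable section, and such a section has to vanish at $z$. The $\|g_i\|$ are bounded, so we obtain a form $F\Omega$ with $F(z)\ne0$ and
\[
\int_X\|F\|^2\exp(nbG)\,\omega^3<\infty .
\]
Since $G\ge0$, the function $F$ extends holomorphically to the cone over $\cD$. It is a square integrable modular form of weight $k\ge3$, hence a cusp form.

Now take a test map. At the centre of $B_\tau$ the eigenvalues of $q_1$ lie between $\eta^{-C}$ and $\eta^C$. The elements of $\Gamma$ which move the centre by a bounded distance thus have entries of polynomial size in $\eta$. So the fibres of $B_\tau\to X$ have at most polynomially many points. The mean value inequality on $B_\tau$ and Corollary~\ref{cor:ord} give, for every $\varepsilon>0$,
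\[
\|F\|^2\circ f\le C|\sigma|^{-7}\exp\Big(-nb\inf_{B_\tau}G\Big)\le C'|s|^{2nb\kappa\mu-7-\varepsilon}.
\]
If $\mu\neq0$, then $\mu\ge\frac12$, and our choice of $n$ implies $\|F\|^{2/n}\circ f=O(|s|^{2\mu})$. This estimate is trivial for $\mu=0$. By Lemma~\ref{lem:asymp}(4), $F$ is $d$--admissible.
\end{proof}

For forms of weight $2$ a computation with characters, in the style of the Reid--Tai criterion \cite{Tai}, is enough. For $\Gamma_t$ the character $\det$ is trivial. For $\Gamma_t^+$ a form of weight $2$ has this character if it changes sign under $\iota$; such forms are called \emph{antisymmetric}.

\begin{Prop}\label{prop:two}
Every cusp form $F$ of weight $2$ and character $\det$ is $3$--admissible.
\end{Prop}
\begin{proof}
We take $n=1$. Fix a test map and a value of $w$, and put $\zeta=\exp(2\pi i/e)$. Write $\gamma_sa_0=\zeta^{-k}a_0$ with $0\le k<e$. Choose an isotropic eigenvector $a_\infty$ of $\gamma_s$ with $(a_0,a_\infty)=1$, and an eigenbasis $v_1,v_2,v_3$ of $\langle a_0,a_\infty\rangle^\perp$. We normalize $a$ by $(a,a_\infty)=1$. Then $a(\zeta\sigma,\cdot)=\zeta^k\gamma_sa(\sigma,\cdot)$.

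The functions $z_i=(a,v_i)$ are affine coordinates of $a$ on the quadric. Under $\sigma\mapsto\zeta\sigma$ they are multiplied by powers $\zeta^{k_i}$ with $0\le k_i<e$. By the invariance of $\Omega$, the form $Z^*\Omega$ is a constant multiple of the product of the three forms
\[
dz_i+\big((Na,v_i)-(Na,a_\infty)z_i\big)\,d\tau .
\]
In the basis $d\tau,dw_1,dw_2$ their coefficients are holomorphic in $(\sigma,w)$ and transform like $z_i$, so they are divisible by $\sigma^{k_i}$. Since $|F(Z)|P(Z)$ is bounded, Lemma~\ref{lem:asymp}(1) shows that $F(Z)$ is holomorphic along $\sigma=0$, and vanishes there if $N\ne0$.

Write $Z^*(F\Omega)=h\,d\tau\wedge dw_1\wedge dw_2$. As $F\Omega$ is $\Gamma$--invariant and homogeneous of degree $1$, we have $h(\zeta\sigma,\cdot)=\zeta^kh$. We claim that $\sigma^{k+1}$ divides $h$. It then follows that $s=\sigma^e$ divides $h$. So the density of $f^*(\|F\|^2\omega^3)$, a constant times $|h/s|^2/P(Z)$, is bounded.

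Let $k=0$. If $N\ne0$, the claim holds because $F(Z)$ vanishes at $\sigma=0$. If $N=0$, it holds because every $\partial z_i/\partial\tau$ does.

Let $k>0$. The nonzero space $V_0$ is orthogonal to $a_0$ and $a_\infty$, so we may take $v_1\in V_0$, and then $k_1=k$. This proves the claim unless $N=0$ and $k_2=k_3=0$. In that case the eigenvalue $\zeta^k$ has multiplicity at least $3$, so it is real and $\gamma=-1$ on $v_1^\perp$. It suffices to show that $F$ vanishes on $H_{v_1}$.

The element $\gamma$ has determinant $1$, so it comes from a symplectic automorphism $g$ of the period lattice $\Lambda$, with $g^2=\pm1$. If $g^2=-1$, the eigenvalue $-1$ of $\gamma$ would have multiplicity $2$. Thus $g$ is an involution. Its eigenlattices $\Lambda_\pm$ are orthogonal of rank $2$, and $2\Lambda\subset\Lambda_+\oplus\Lambda_-$. The subgroup $\Gamma(2)\times\Gamma(2)$ of $\mathrm{SL}(\Lambda_+)\times\mathrm{SL}(\Lambda_-)$ therefore preserves $\Lambda$. So the restriction of $F$ to $H_{v_1}\cong\HH_1\times\HH_1$ is a cusp form of weight $2$ for the principal congruence subgroup $\Gamma(2)$ in each variable. It is zero because $X(2)$ has genus $0$.
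\end{proof}

\section{Conclusions}\label{sec:concl}

It only remains to choose the parameter $u$.

\begin{Thm}\label{thm:main}
\begin{enumerate}
\item $\A_t^+$ is of general type for every $t\ge2647$.
\item Let $t\ge17$ and suppose that $\Gamma_t$ has a nonzero cusp form of weight $2$. Then $\A_t$ is of general type. If the form is antisymmetric, so is $\A_t^+$.
\end{enumerate}
\end{Thm}
\begin{proof}
For (1) take $u=50/9>5\pi/3$, so that $\kappa=2/3$. Since $u^5<5293<2t$, we have $c<1$ and $1+c<3\kappa$. Now apply Propositions~\ref{prop:forms} and~\ref{prop:crit} with $d=3$. Part (2) follows from Propositions~\ref{prop:two} and~\ref{prop:crit}.
\end{proof}

Gritsenko, Poor and Yuen \cite{GPY} constructed nonzero antisymmetric cusp forms of weight $2$ for $t=587$, $713$ and $893$. So $\A_t^+$ is of general type for these values too. In view of \cite[Theorem~1.5]{GH} we obtain

\begin{Cor}
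The moduli space of Kummer surfaces associated to $(1,p)$--polarized abelian surfaces is of general type for $p=587$ and for all primes $p\ge2647$.
\end{Cor}

\begin{Thm}\label{thm:sub}
\begin{enumerate}
\item If $t\ge4428$, then every surface in $\A_t$ is of general type, with the exception of finitely many Humbert surfaces.
\item If $t\ge141676$, there is a finite union $\mathcal H$ of Humbert surfaces such that every subvariety of $\A_t$ of positive dimension not contained in $\mathcal H$ is of general type. Every nonconstant holomorphic map from $\C$ to the Satake compactification has its image in the boundary or in the closure of $\mathcal H$.
\end{enumerate}
\end{Thm}
\begin{proof}
For $d=2$ or $d=1$ take $u=10\pi/(3d)$, so that $d\kappa=5/3$. The hypotheses of Proposition~\ref{prop:forms} hold if $c<2/3$, that is, if
\[
t>\frac98\Big(\frac{10\pi}{3d}\Big)^5 .
\]
The right hand side is $4427.3\ldots$ for $d=2$ and $141675.7\ldots$ for $d=1$.

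Consider the union of $X\setminus X^\circ$ and the common zero set of all $d$--admissible forms. It is Zariski closed, and by Proposition~\ref{prop:forms} it is covered by the countably many Humbert surfaces. So each of its finitely many components lies in one of them. Proposition~\ref{prop:crit} gives the assertions about surfaces, curves and entire curves. Finally, $\A_t$ itself is of general type because it is a double cover of $\A_t^+$.
\end{proof}

The same proof with $u=25/2$ and $\kappa=3/2$ shows that Theorem~\ref{thm:sub}(2) holds for $\A_t^+$ as soon as $t\ge610352$.

We do not claim that any of these bounds is optimal. The geometric genus of $\A_p^+$ is positive for all primes $p>241$ by \cite{Ibu}, but our results leave its Kodaira dimension open for $241<p<2647$, $p\ne587$. Nor do we know whether Theorem~\ref{thm:sub}(2) holds for all the primes in Erdenberger's theorem. Our values of $u$ are the best ones for the inequality $1+c<d\kappa$, so smaller bounds would require finer local estimates or a different Green function.

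\end{document}
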